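\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{{\sc Theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmA}{{\sc Theorem A}}
\newtheorem*{thmB}{{\sc Theorem B}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\ff{\mathbf{f}}
\def\va{\mathbf{a}}
\def\vb{\mathbf{b}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Wr}{\operatorname{Wr}}
\newcounter{mysection}
\newcommand{\mysection}[1]{\refstepcounter{mysection}\par\bigskip{\bf\arabic{mysection}.\,\,#1.} }

\begin{document}

\begin{center}
{\large\bf On Groshev's theorem for manifolds without monotonicity}%
\footnote{{\it Key words and phrases}\/: metric Diophantine approximation,
non-degenerate manifolds, Duffin--Schaeffer problem.
{\it Mathematics Subject Classification}\/: 11J83, 11J13, 11K60.}
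\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mysection{Introduction}
The following notation is used throughout. For a vector $\va$, $|\va|$ is
the supremum norm and $|\va|_2$ the Euclidean norm. For a set $S$, $|S|$ is
its Lebesgue measure, and $\|y\|$ is the distance from $y\in\RR$ to $\ZZ$.
The height $H(P)$ of a polynomial is the largest modulus of its
coefficients. The letter $Q$ denotes a power of $2$. Constants in $\ll$ and
$\asymp$ may depend on the map under study and on a fixed neighbourhood in
its domain; any further dependence is shown by a subscript. We take $n\ge2$,
and $\Psi:\NN\to[0,\infty)$ is an arbitrary function.

Let $U\subset\RR^d$ be open. A map $\ff=(f_1,\dots,f_n):U\to\RR^n$ is
{\sl non-degenerate at} $x_0$ if, for some $l$, it is $C^l$ near $x_0$ and
its partial derivatives at $x_0$ of orders $1,\dots,l$ span $\RR^n$. It is
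{\sl non-degenerate} if this holds at almost every point. Let $W(\ff,\Psi)$
be the set of $x\in U$ for which
\begin{equation}\label{ineq}
\|\va\cdot\ff(x)\|<\Psi(|\va|)
\end{equation}
has infinitely many solutions $\va\in\ZZ^n\setminus\{0\}$. The size of this
set is expected to be governed by the sum
\begin{equation}\label{sum}
\sum_{H=1}^\infty H^{n-1}\Psi(H).
\end{equation}

\smallskip{\bf Polynomials.}
Let $W_n(\Psi)$ be the set of real $x$ such that $|P(x)|<\Psi(H(P))$ for
infinitely many integral $P$ of degree at most $n$. For monotonic $\Psi$
this set is null if (\ref{sum}) converges (Bernik \cite{Bernik}) and has full
measure otherwise (Beresnevich \cite{B99}). In \cite{B05} Beresnevich
removed monotonicity from the convergence statement. He conjectured that the
same can be done for every non-degenerate map. He also asked whether the
divergence statement survives without monotonicity, as an analogue of the
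Duffin--Schaeffer problem.

\smallskip{\bf Manifolds.}
For monotonic $\Psi$ and non-degenerate $\ff$, the convergence case was
settled in \cite{B02,BKM} and the divergence case in \cite{BBKM}. Earlier
work, such as \cite{DRV}, needed curvature conditions. For arbitrary $\Psi$,
convergence is known for curves (Budarina and Dickinson \cite{BD}) and for
suitably curved hypersurfaces \cite{HSS}. It extends to manifolds that can be
fibred into non-degenerate curves. This covers analytic manifolds
\cite{B05}, and the recent fibring lemmas of \cite{CSTY,Zhao} apply when
$\ff$ has extra derivatives, $\max(n,l+1)$ of them in \cite{Zhao}.
Divergence for arbitrary $\Psi$ is known in the ambient space $\RR^n$, the
last case $n=2$ being due to Beresnevich and Velani \cite{BV10}. We know of
no such result for general non-degenerate manifolds.

Our first theorem is the conjecture of \cite{B05}, with no additional
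smoothness. The second, which is the main result, is its converse in every
dimension greater than one.

\begin{theorem}\label{T1}
If $\ff$ is non-degenerate and {\rm(\ref{sum})} converges, then
$|W(\ff,\Psi)|=0$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\ff$ be a non-degenerate $C^\infty$ map whose differential has rank at
least $2$ almost everywhere. If {\rm(\ref{sum})} diverges, then
$|U\setminus W(\ff,\Psi)|=0$. For $n\ge3$ this remains true when $\va$ in
{\rm(\ref{ineq})} is required to be primitive and to lie in a given
non-empty open cone $\cC\subset\RR^n$.
\end{theorem}

Thus {\it on a smooth non-degenerate manifold of dimension at least two, the
$\Psi$-approximable points form a null set or a set of full measure according
as {\rm(\ref{sum})} converges or diverges, whatever $\Psi$ is.}

In \S\ref{sec:end} we deduce the answer to Beresnevich's Duffin--Schaeffer
problem for irreducible polynomials in two or more variables. We do not
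settle the divergence case for curves, and so the problem in one variable
remains open. Partial results for it are also given in \S\ref{sec:end}.

\mysection{Subcases of Theorem~\ref{T1}}
A {\sl form} is a function $F=a_0+\va\cdot\ff$ with real coefficients. It is
{\sl integral} if $(a_0,\va)\in\ZZ^{n+1}$, and its {\sl height} is $|\va|$.

It is enough to work near a point $x_0$ of non-degeneracy. If $l=1$, then
$\ff$ is a submersion near $x_0$, and the theorem follows from the
Borel--Cantelli Lemma in $\RR^n$. So let $l\ge2$.

\begin{lemma}\label{L1}
There is a ball $B_0$ centred at $x_0$ such that every form $F$ with
$\va\ne0$ has $\nabla F\ne0$ almost everywhere in $B_0$, and
$$
\int_{\{x\in D:\,|F(x)|<\delta\}}|\nabla F|\,dx\ll\delta\sigma^{d-1}
$$
for every $\delta>0$ and every ball $D\subset B_0$ of radius $\sigma$.
\end{lemma}

\begin{proof}
We may assume $|\va|=1$. For some $1\le p\le l$ the part of degree $p$ of
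the Taylor expansion of $\va\cdot\ff$ at $x_0$ is non-zero. Hence there is a
basis $v_1,\dots,v_d$ of unit vectors with
$\partial_{v_i}^p(\va\cdot\ff)(x_0)\ne0$ for all $i$. This condition is open
in $(\va,x_0)$. By compactness, finitely many bases serve all $\va$
throughout one ball $B_0$.

On a segment in $B_0$ parallel to $v_i$, the function $\partial_{v_i}F$ has
fewer than $l$ zeros by Rolle's theorem. This gives the first claim. It also
shows that the integral of $|\partial_{v_i}F|$ over the part of the segment
where $|F|<\delta$ is at most $2l\delta$. Integrate over the segments and sum
over $i$.
\end{proof}

By Lemma~\ref{L1} we need only consider points $x_0$ at which no $\nabla f_i$
vanishes. Shrink $B_0$ so that $|\nabla f_i|\gg1$ on $B_0$ for all $i$, and so
that the derivatives of $\ff$ of order at most $2$ are bounded there. Let $B$
be a sufficiently small concentric ball. Since (\ref{sum}) converges,
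$\Psi(H)\le H^{1-n}$ for large $H$, and only large $H$ matter.

As in \cite{B05}, we sort the solutions of $|F(x)|<\Psi(H)$, with $F$
integral of height $H$, into three cases:
$$
|\nabla F(x)|\ge1,\qquad H^{-1/10}\le|\nabla F(x)|<1,\qquad
|\nabla F(x)|<H^{-1/10}.
$$
We show that each case occurs for infinitely many $H$ only on a null subset
of $B$.

A form of height $H$ has $|a_j|=H$ for some $j\ge1$. Choose $i\ge1$ with
$i\ne j$, and fix all coefficients except $a_0$ and $a_i$. This distributes
the integral forms of height $H$ among $\ll H^{n-2}$ {\sl classes}.

For $\kappa\in2^{\ZZ}$ consider the system
\begin{equation}\label{sys}
|F(x)|<\Psi(H),\qquad\kappa\le|\nabla F(x)|<2\kappa .
\end{equation}
Cover $B$ by $\ll\sigma^{-d}$ balls $D\subset B_0$ of a small radius
$\sigma$. If (\ref{sys}) holds at a point of $D$, then throughout $D$
\begin{equation}\label{taylor}
|\nabla F|\ll\kappa+H\sigma,\qquad |F|\ll\Psi(H)+(\kappa+H\sigma)\sigma .
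\end{equation}
Consider those $D$ in which at most $N$ forms of each class have solutions of
(\ref{sys}). By Lemma~\ref{L1}, the solutions in all these balls have total
measure
\begin{equation}\label{count}
\ll NH^{n-2}\Psi(H)/(\kappa\sigma).
\end{equation}

\mysection{The case of a big derivative}
Here $1\le\kappa\ll H$. Take $\sigma=\min(\kappa/H,1/\kappa)$. By
(\ref{taylor}), $|\nabla F|\ll\kappa$ and $|F|\ll1$ at the centre of $D$.
Within a class, the first bound leaves $\ll\kappa$ values of $a_i$. The
second then leaves $O(1)$ values of $a_0$. So $N\ll\kappa$, and
(\ref{count}) is
$$
\ll H^{n-2}\Psi(H)\max(H/\kappa,\kappa).
$$
The sum over $\kappa$ is $\ll H^{n-1}\Psi(H)$, and the Borel--Cantelli Lemma
applies.

\mysection{The case of a medium derivative}
Here $\frac12H^{-1/10}\le\kappa<1$, and we adapt the argument with two free
coefficients from \cite[\S4]{B05}. Take $\sigma=1/(H\kappa^2)$. Then
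(\ref{taylor}) gives $|\nabla F|\ll H^{1/5}$ and $|F|\ll H^{-3/5}$ on $D$.

Suppose that two forms of one class have solutions in $D$. Their difference
$b_0+bf_i$ obeys the same bounds, and $b\ne0$ as $H$ is large. Thus, for a
suitable constant $C$, the ball $D$ lies in
$$
Z_H=\{x\in B_0:\ \|bf_i(x)\|<CH^{-3/5}\text{ for some }i\text{ and some
integer }0<b\le CH^{1/5}\}.
$$
By Lemma~\ref{L1}, $|\{x\in B_0:\|bf_i(x)\|<\delta\}|\ll\delta$. So the union
of the $Z_H$ with $Q/2<H\le Q$ has measure $\ll Q^{-2/5}$, and almost every
point lies in only finitely many $Z_H$.

For the balls not contained in $Z_H$ we may take $N=1$, and (\ref{count})
becomes $\kappa H^{n-1}\Psi(H)$. Summing over $\kappa$ and $H$ finishes this
case.

\mysection{The case of a small derivative}
We use the following special case of \cite[Theorem 1.4]{BKM}, valid for all
$n\ge1$.

\begin{thmA}
Let $\ff$ be non-degenerate at $x_0$. There are $\gamma>0$ and a
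neighbourhood of $x_0$ such that, for any ball $B$ in it and any
$0<\delta\le1$, $T\ge1$, $K>0$ with $\delta KT^{n-1}\le1$, the set of
$x\in B$ for which
$$
\|\va\cdot\ff(x)\|<\delta,\qquad|\nabla(\va\cdot\ff)(x)|<K,\qquad0<|\va|<T
$$
has a solution $\va\in\ZZ^n$ is of measure
$\ll_B\max(\delta,\delta KT^{n-1})^\gamma$.
\end{thmA}

Take $\delta=(Q/2)^{1-n}$, $K=(Q/2)^{-1/10}$ and $T=2Q$. The heights
$Q/2<H\le Q$ then contribute a set of measure $\ll_BQ^{-\gamma/10}$. This is
summable over $Q$, and Theorem~\ref{T1} is proved.

\mysection{Hyperplane sections}\label{sec:hyp}
We turn to Theorem~\ref{T2}. For $n=2$ the map is a submersion almost
everywhere, and the theorem follows from \cite{BV10}. So let $n\ge3$.

The plan is to move along a level curve of one form and count how often a
second form is close to an integer. Where the second form varies quickly, the
two events are nearly independent (\S\ref{sec:cross}). The remaining points
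make up a small part of the curve and will be discarded (\S\ref{sec:tan}).
Both steps require the level curve to be non-degenerate in its hyperplane.

It suffices to prove that each point of non-degeneracy at which the rank is
at least $2$ has a neighbourhood in which the conclusion holds almost
everywhere. Choose local coordinates $(s,t,z)\in\RR\times\RR\times\RR^{d-2}$
centred at this point, with $s$ and $t$ equal to two components of $\ff$ up
to additive constants. Let $V\cong\RR^{n+1}$ be the space of forms, with the
Euclidean structure of the coefficient vectors. Then $1,s,t\in V$.
Non-degeneracy says that no non-zero element of $V$ has zero Taylor series at
the origin.

The first lemma is a variant of the fibring lemmas cited above.

\begin{lemma}\label{L2}
There is a polynomial map $\gamma:\RR^2\to\RR^{d-2}$ with $\gamma(0)=0$ such
that $(s,t)\mapsto\ff(s,t,\gamma(s,t))$ is non-degenerate at the origin.
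\end{lemma}

\begin{proof}
Let $N(\gamma)$ consist of the $G\in V$ for which $G(s,t,\gamma(s,t))$ has
zero Taylor series. Choose $\gamma$ with $\dim N(\gamma)$ minimal, and
suppose $0\ne G\in N(\gamma)$. For some $p\ge1$, the space $N(\gamma)$ is
already defined by the vanishing of the Taylor coefficients of degree less
than $p$. Hence $N(\gamma+s^pv)\subset N(\gamma)$ for all $v\in\RR^{d-2}$.

The Taylor series of $G(s,t,\gamma(s,t)+z)$ is non-zero. The substitution
$z=s^pv$ takes distinct monomials in $s,t,z$ to distinct monomials in
$s,t,v$. It therefore yields a series in $s,t$ whose coefficients are
polynomials in $v$, not all zero. So $G\notin N(\gamma+s^pv)$ for some $v$,
which contradicts minimality.
\end{proof}

Non-degeneracy is an open condition. Hence the maps
$(s,t)\mapsto\ff(s,t,\gamma(s,t)+z)$ are non-degenerate on a fixed
neighbourhood of the origin for all small $z$. By Fubini's theorem we may
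assume from now on that $d=2$.

If $F\in V$ and the curve $F=0$ is locally a graph $t=\varphi_F(s)$, we write
$$
G_F(s)=G(s,\varphi_F(s))\qquad(G\in V).
$$
The next lemma is a local version of a classical fact: a general hyperplane
section of an irreducible variety of dimension at least two, not itself
contained in a hyperplane, spans its hyperplane.

\begin{lemma}\label{L3}
There is a form $F=a_0+\va\cdot\ff$ with $\va\in\cC$, $F(0)=0$ and
$\partial_tF(0)\ne0$ such that $G_F$ has zero Taylor series at $0$ only for
$G\in\RR F$.
\end{lemma}

\begin{proof}
Let $V_0=\{F\in V:F(0)=0\}$, and let $\Omega$ be the non-empty open subset of
$V_0$ where $\va\in\cC$ and $\partial_tF(0)\ne0$. For $F\in\Omega$ let
$R_F:V\to\RR[[s]]$ send $G$ to the Taylor series of $G_F$. Let $R_F^p$ be its
truncation at degree $p$.

Choose $F$ and $p$ for which the rank of $R_F^p$ is greatest. On a small ball
$\Omega'\subset\Omega$ around this $F$ the rank remains greatest. There
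$\ker R_F=\ker R_F^p$, and this subspace of $V_0$ depends smoothly on $F$. It
contains $F$, so
$$
\ker R_F=\RR F\oplus E_F,\qquad E_F=\{G\in\ker R_F:\partial_tG(0)=0\},
$$
and $E_F$ also depends smoothly on $F$. We must show that $E_F=0$.

Let $G\in E_F$ vary smoothly with $F$. Let $\dot G\in V_0$ be its derivative
when $F$ moves in a direction $P\in V_0$. Differentiate the identities
$R_F(G)=0$ and $R_F(F)=0$, and eliminate the derivative of $\varphi_F$. This
gives
$$
R_F(\dot G)=Y\,R_F(P),\qquad Y=R_F(\partial_tG)/R_F(\partial_tF)\in\RR[[s]],
$$
where $R_F$ is applied to the partial derivatives in the obvious sense.

The series $Y$ does not depend on $P$. So multiplication by $Y$ preserves the
finite-dimensional space $R_F(V_0)$, which is non-zero since it contains $s$.
But $Y$ has no constant term. Considering a non-zero element of $R_F(V_0)$ of
the highest order, we find $Y=0$. Thus $R_F(\dot G)=0$. Also
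$\partial_t\dot G(0)=0$, so $\dot G\in E_F$. The family $E_F$ is closed under
differentiation, and is therefore constant on $\Omega'$.

Suppose it contains a form $G\ne0$, and let $G^*(s,t)$ be the lowest non-zero
homogeneous part of the Taylor series of $G$. Then $G^*(1,\varphi_F'(0))=0$
for all $F\in\Omega'$. Adding small multiples of $s$ to $F$ gives infinitely
many values of $\varphi_F'(0)$. Hence $G^*=0$, a contradiction.
\end{proof}

Fix a form $F_0=a_0+\va_0\cdot\ff$ as in Lemma~\ref{L3}, scaled so that
$|\va_0|=1$. Choose a compact neighbourhood $\cN$ of $F_0$ in $V$ and a
rectangle $I_0\times J_0$ about the origin with the following property. For
$F\in\cN$ we have $|\partial_tF|\asymp1$ on the rectangle, and the zero set
of $F$ in it is the graph of $\varphi_F$ over $I_0$.

Put $\Wr(g,h)=gh'-g'h$. Let $\cF$ be the family of all functions $G_F$ and
$\Wr(G_F,K_F)$, where $F\in\cN$ and $G,K$ are orthonormal forms perpendicular
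to $F$.

For $F=F_0$ the Taylor series of $G_F$ and $K_F$ are linearly independent, by
Lemma~\ref{L3}. So $G_F$ and $\Wr(G_F,K_F)$ have non-zero Taylor series. By
compactness we can shrink $\cN$ and $I_0$ and find $k\ge1$ such that every
$g\in\cF$ satisfies $|g^{(p)}|\gg1$ throughout $I_0$ for some $0\le p\le k$.
We may also assume that all derivatives of order at most $k$ are uniformly
bounded.

Recall that $g$ is {\sl $(C,\alpha)$-good} on $I_0$ if
$|\{s\in I:|g(s)|<\varepsilon\sup_I|g|\}|\le C\varepsilon^\alpha|I|$ for all
intervals $I\subset I_0$ and all $\varepsilon>0$. Uniformly in $g\in\cF$:
\begin{itemize}
\item[(a)] $g$ has at most $k$ zeros in $I_0$, by Rolle's theorem;
\item[(b)] $\sup_I|g|\gg_I1$ for each interval $I\subset I_0$, by the mean
value theorem for divided differences;
\item[(c)] $g$ is $(C,1/k)$-good on $I_0$ for a fixed $C$, by
\cite[Lemma 3.3]{KM}. (The case $p=0$ is trivial.)
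\end{itemize}
Since $F_F=0$, for {\it arbitrary} $G,K\in V$ the functions $G_F$,
$\Wr(G_F,K_F)$ and $G_F'=\Wr(1,G_F)$ are scalar multiples of members of
$\cF$.

\mysection{The case of a transversal crossing}\label{sec:cross}

\begin{lemma}\label{L4}
Let $F\in\cN$, $G\in V$, $\psi\ge0$, and let $I\subset I_0$ be an interval of
length $\ell$. Then
$$
|\{s\in I:\ \|G_F(s)\|<\psi,\ |G_F'(s)|\ge1/\ell\}|\ll\psi\ell,
$$
with a constant independent of $F$, $G$, $\psi$ and $I$.
\end{lemma}

\begin{proof}
Since $s\in V$, each function $G_F'-c=(G-cs)_F'$ either vanishes identically
or has at most $k$ zeros. So for $\kappa=2^j/\ell$, $j\ge0$, the set of
$s\in I$ with $\kappa\le|G_F'(s)|<2\kappa$ is a union of $O(1)$ intervals.

On such an interval, of length $\lambda$, the function $G_F$ is monotonic and
its range has length at most $2\kappa\lambda$. Hence $\|G_F\|<\psi$ on a
subset of measure at most $2\psi(2\kappa\lambda+2)/\kappa$. The lengths
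$\lambda$ add up to at most $\ell$, and $\sum_\kappa1/\kappa=2\ell$.
\end{proof}

\mysection{The case of a tangency}\label{sec:tan}
We need the theorem of Kleinbock and Margulis on marked points
\cite[Theorem 4.1]{KM}, in dimension one and with $\rho=1$.

\begin{thmB}
Let $\cS$ be a partially ordered set whose chains have at most $N$ elements.
Let $I$ be an open interval and $\tilde I$ the concentric interval $3^N$
times as long. For $\Delta\in\cS$ let $\psi_\Delta\ge0$ be continuous and
$(C,\alpha)$-good on $\tilde I$, with $\sup_I\psi_\Delta\ge1$. Suppose that at
each point of $\tilde I$ only finitely many $\psi_\Delta$ are less than $1$.

Then, for $\varepsilon>0$, every $s\in I$ outside a set of measure
$\ll_{N,C}\varepsilon^\alpha|I|$ admits a chain $\Sigma\subset\cS$ such that
$\varepsilon\le\psi_\Delta(s)\le1$ for $\Delta\in\Sigma$, and
$\psi_\Delta(s)\ge1$ for every $\Delta\notin\Sigma$ comparable with all
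members of $\Sigma$.
\end{thmB}

The embedding in the next proof follows \cite{BKM}. Two features are specific
to our setting. The forms that are constant on the curve must be left out of
$\cS$, and the estimate has to improve with the index of the lattice. Put
$\beta=1/(k(n+1))$.

\begin{lemma}\label{L5}
Let $I$ be an open interval of length $\ell$ whose concentric $3^{n+1}$-fold
dilation lies in $I_0$. Let $F\in\cN$ have linear part proportional to
$\va\in\ZZ^n$, where $0<|\va|\le Q$. Let $\Lambda$ be a subgroup of index $m$
in the group $\ZZ^{n+1}$ of integral forms, and let $0<\theta\le1$. Then the
set of $s\in I$ for which
\begin{equation}\label{tan}
|G_F(s)|<\theta(Q/2)^{1-n},\qquad|G_F'(s)|<1/\ell,\qquad|\vb|\le Q
\end{equation}
for some $G=b_0+\vb\cdot\ff\in\Lambda$ with $\vb\notin\RR\va$ has measure
$\ll_I(\theta/\min(m,Q))^\beta$.
\end{lemma}

\begin{proof}
Put $\delta=\theta Q^{1-n}$ and define the injective linear map
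$$
h_s:V\to\RR^{n+3},\qquad
h_s(G)=\big(G_F(s)/\delta,\ G_F'(s),\ b_0/Q,\ \vb/Q\big).
$$
Then (\ref{tan}) implies $|h_s(G)|_2<C_1$, where $C_1$ depends on $I$.

Let $\cS$ be the set of non-zero primitive subgroups of $\Lambda$, ordered by
inclusion, {\it except} those of rank one generated by a form with
$\vb\in\RR\va$. For $\Delta\in\cS$ of rank $r$, let $\det\Delta\ge1$ be its
covolume in its linear span, and let $\phi_\Delta(s)$ be the covolume of
$h_s(\Delta)$. Choose an orthonormal basis $G^1,\dots,G^r$ of the span of
$\Delta$ with $G^1,\dots,G^{r-1}$ perpendicular to $F$. The Gram determinant
gives
\begin{multline*}
\phi_\Delta^2=\frac{(\det\Delta)^2}{Q^{2r}}\Big(1
+\frac{Q^2}{\delta^2}\sum_i(G^i_F)^2+Q^2\sum_i\big((G^i_F)'\big)^2\\
+\frac{Q^4}{\delta^2}\sum_{i<j}\Wr(G^i_F,G^j_F)^2\Big).
\end{multline*}
Thus $\phi_\Delta$ is comparable to the maximum of the moduli of boundedly
many $(C,1/k)$-good functions. So it is $(C',1/k)$-good on $I_0$, with $C'$
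fixed. Also $\phi_\Delta\ge Q^{-r}\det\Delta$, so only finitely many
$\phi_\Delta(s)$ lie below any given bound.

We now bound $\sup_I\phi_\Delta$ from below, using (b) and $n\ge3$.
\begin{itemize}
\item If $r=1$, a generator of $\Delta$ has $\vb\notin\RR\va$. Its distance
from $\RR F$ is at least $|\va\wedge\vb|_2/|\va|_2\gg1/Q$. Hence
$\sup_I\phi_\Delta\gg_I1/(Q\delta)\ge Q/\theta$.
\item If $r=2$, the term with $G^1_F$ gives
$\sup_I\phi_\Delta\gg_I1/(Q\delta)\ge Q/\theta$.
\item If $r\ge3$, the term with $\Wr(G^1_F,G^2_F)$ gives
$\sup_I\phi_\Delta\gg_IQ^{n+1-r}\det\Delta/\theta$. The right side is at least
$Q/\theta$ for $r\le n$, and equals $m/\theta$ for $r=n+1$.
\end{itemize}
So for some $c_I>0$ we always have
$\sup_I\phi_\Delta\ge c_I\min(m,Q)/\theta$. Write the right side as
$\mu^{n+1}$. We may assume $\mu>\max(1,C_1)$, as otherwise the lemma is
trivial.

Apply Theorem B with $\psi_\Delta=\mu^{-r}\phi_\Delta$ and
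$\varepsilon=C_1/\mu$. The exceptional set has the required measure. Let $s$
lie outside it, let $\Sigma$ be its chain, and take $G\in\Lambda$ with
$\vb\notin\RR\va$.

Let $\Delta$ be the largest member of $\Sigma\cup\{0\}$ not containing $G$,
and put $\psi_0=1$. Let $\Delta'$ be the smallest primitive subgroup
containing $\Delta$ and $G$. Then $\Delta'\in\cS$, because in rank one it is
generated by a rational multiple of $G$. Moreover $\Delta'$ is comparable
with every member of $\Sigma$. Therefore
$$
\varepsilon\le\psi_{\Delta'}(s)\le\psi_\Delta(s)\,|h_s(G)|_2/\mu
\le|h_s(G)|_2/\mu .
$$
Hence $|h_s(G)|_2\ge C_1$, and (\ref{tan}) fails.
\end{proof}

\mysection{Completion of the proof of Theorem~\ref{T2}}
We use the standard divergence form of the Borel--Cantelli Lemma (see
\cite[Ch.~1]{Spr}). If $E_1,E_2,\dots$ are measurable subsets of a bounded
set and $\sum|E_i|=\infty$, then
\begin{equation}\label{BC}
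|\limsup E_i|\ge\limsup_{N\to\infty}
\Big(\sum_{i\le N}|E_i|\Big)^2\Big/\sum_{i,j\le N}|E_i\cap E_j| .
\end{equation}

Decreasing $\Psi$ on each dyadic block if necessary, we may assume that
(\ref{sum}) still diverges while
\begin{equation}\label{block}
\sum_{Q/2<H\le Q}H^{n-1}\Psi(H)\le1\qquad\text{for every }Q.
\end{equation}

Choose a neighbourhood $B_0\subset I_0\times J_0$ of the origin and an open
cone $\cC'\subset\cC$ around $\va_0$ such that
$$
(\va\cdot\ff-\va\cdot\ff(y))/|\va|\in\cN\qquad
\text{for all }\va\in\cC',\ y\in B_0.
$$
We take $\cC'$ so narrow that it contains no pair of opposite vectors. Let
$\cA$ be the set of primitive integer vectors in $\cC'$. No two of them are
proportional.

For large $H$, the vectors of $\cC'$ of height $H$ include an
$(n-1)$-dimensional cube of side $\gg H$. As $n-1\ge2$, a positive proportion
of its integer points are primitive. Hence
$\sum_{\va\in\cA}\Psi(|\va|)=\infty$.

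Let $I\times J\subset B_0$ be a small open square of side $\ell$, with $I$ as
in Lemma~\ref{L5}, and let $s_I$ be the midpoint of $I$. For $\va\in\cA$ the
set
$$
U_{\va}=\{\va\cdot\ff(s_I,t):t\in J\}
$$
is an interval of length $\asymp|\va|\ell$. For $u\in U_{\va}$ put
$F=F_{\va,u}=(\va\cdot\ff-u)/|\va|\in\cN$. The map
\begin{equation}\label{param}
I\times U_{\va}\to\RR^2,\qquad(s,u)\mapsto(s,\varphi_{F_{\va,u}}(s))
\end{equation}
is injective and has Jacobian $\asymp1/|\va|$. Its image lies within distance
$O(\ell)$ of the centre of the square, and $\va\cdot\ff=u$ at the image of
$(s,u)$.

Let $X_{\va,u}$ be the set of $s\in I$ for which there is an integral form
$G=b_0+\vb\cdot\ff$ with
$$
\vb\in\cA\setminus\{\va\},\qquad|\vb|\ge|\va|,\qquad
|G_F(s)|<\Psi(|\vb|),\qquad|G_F'(s)|<1/\ell .
$$
To estimate its measure, fix $Q\ge|\va|$ and consider the heights $H=|\vb|$
in $(Q/2,Q]$. We divide them into two groups.

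The heights with $H^{n-1}\Psi(H)\le Q^{-\beta/2}$ are treated all at once.
Lemma~\ref{L5} with $\Lambda=\ZZ^{n+1}$ and $\theta=Q^{-\beta/2}$ shows that
they contribute $\ll_IQ^{-\beta^2/2}$.

By (\ref{block}), at most $Q^{\beta/2}$ heights remain, and we treat them one
at a time. A form of height $H$ belongs to one of the $n$ subgroups
$\{G:H\mid b_j\}$, $1\le j\le n$, each of index $H$. By Lemma~\ref{L5} with
$\theta=1$, each such height contributes $\ll_IQ^{-\beta}$.

Summing over $Q\ge|\va|$ gives
$$
|X_{\va,u}|\ll_I|\va|^{-\beta^2/2}.
$$
Remove finitely many vectors from $\cA$. We may then assume that
$|X_{\va,u}|\le\ell/2$, $|U_{\va}|\ge2$ and $\Psi(|\va|)<1/2$ for all
$\va\in\cA$ and $u\in U_{\va}$.

Let $E_{\va}$ be the image under (\ref{param}) of the Borel set
$$
\{(s,u):\ \|u\|<\Psi(|\va|),\ s\notin X_{\va,u}\}.
$$
Every point of $E_{\va}$ satisfies (\ref{ineq}). The admissible $u$ have
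measure $\asymp\Psi(|\va|)|\va|\ell$, so
\begin{equation}\label{first}
|E_{\va}|\asymp\Psi(|\va|)\ell^2 .
\end{equation}

Now let $\va\ne\vb$ be in $\cA$ with $|\va|\le|\vb|$, and put
$G=\vb\cdot\ff$. Suppose that $(s,u)$ represents a point of $E_{\va}$ which
also lies in $E_{\vb}$. Then $\|G_F(s)\|<\Psi(|\vb|)$. Since
$s\notin X_{\va,u}$, we must have $|G_F'(s)|\ge1/\ell$. Apply Lemma~\ref{L4}
for each $u$ and integrate. This gives
\begin{equation}\label{second}
|E_{\va}\cap E_{\vb}|\ll\Psi(|\va|)\Psi(|\vb|)\ell^2 .
\end{equation}

The constants in (\ref{first}) and (\ref{second}) do not depend on the
square. By (\ref{BC}), the points lying in infinitely many $E_{\va}$ have
measure $\gg\ell^2$. They lie within $O(\ell)$ of the centre of the square,
and the square can be arbitrarily small and centred anywhere near the origin.
So the set where the conclusion of the theorem fails has no density point near
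the origin. By Lebesgue's density theorem it is null there, and
Theorem~\ref{T2} is proved.

\mysection{Concluding remarks}\label{sec:end}
Let $m,D\ge1$ and $n=\binom{m+D}{m}-1\ge2$. Denote by $W_{m,D}(\Psi)$ the set
of $x\in\RR^m$ such that $|P(x)|<\Psi(H(P))$ for infinitely many integral
polynomials $P$ of total degree at most $D$. Define $W^*_{m,D}(\Psi)$ in the
same way, with $P$ primitive, irreducible and of degree exactly $D$.

\begin{theorem}\label{T3}
If {\rm(\ref{sum})} converges, then $|W_{m,D}(\Psi)|=0$. If $m,D\ge2$ and
{\rm(\ref{sum})} diverges, then $|\RR^m\setminus W^*_{m,D}(\Psi)|=0$.
\end{theorem}

For $m=1$ the first statement is Theorem 1 of \cite{B05}. The second solves
the analogue in several variables of the Duffin--Schaeffer problem posed
there.

\begin{proof}
Write $P=\sum_{j=0}^na_jM_j$, where the $M_j$ are the monomials. We work
locally near a point $x_0$ at which the $|M_j(x_0)|$ are distinct and
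non-zero. For each $i$ the map $\ff=(M_j/M_i)_{j\ne i}$ is a non-degenerate
analytic immersion, and $P/M_i=a_i+\va\cdot\ff$. Every $P$ has $H(P)=|\va|$
for some $i$. So Theorem~\ref{T1}, applied to a constant multiple of $\Psi$,
gives the first statement.

For the second we may assume $\Psi(H)\le H^{1-n}$. Take $i$ with $|M_i(x_0)|$
greatest, and let $\cC$ be a narrow cone around a coordinate half-axis. For
some $c>0$ we have $|\va\cdot\ff(x)|\le(1-c)|\va|$ whenever $\va\in\cC$ and
$x$ is near $x_0$. So $H(P)=|\va|$ if $|\va|$ is large and $|P(x)|<1$. By
Theorem~\ref{T2}, almost every $x$ near $x_0$ admits infinitely many
primitive solutions $P$.

Put $n'=\binom{m+D-1}{m}-1$, so that $n'\le n-3$. By the first statement,
almost every $x$ satisfies $|R(x)|\gg_xH(R)^{-n'-1/2}$ for all non-zero
integral $R$ of degree less than $D$. By Gelfond's inequality
$H(R_1)H(R_2)\ll H(R_1R_2)$, the same bound holds for products of two such
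polynomials. As $n'+1/2<n-1$, only finitely many solutions are reducible or
of degree less than $D$.
\end{proof}

{\textsf{Hausdorff measures}}. {\it Let $n\ge3$, let $\ff$ be as in
Theorem~\ref{T2}, and let $0<\sigma<1$. If $\sum H^n(\Psi(H)/H)^\sigma$
diverges, then $W(\ff,\Psi)$ has infinite $(d-1+\sigma)$-dimensional
Hausdorff measure.} For monotonic $\Psi$ this is contained in \cite{BDV}.

To prove it, assume $\Psi\le1$. Choose a box, a coordinate $x_i$ and a cone on
which $|\partial_i(\va\cdot\ff)|\asymp|\va|$. Put $r(H)=c\Psi(H)/H$ and apply
Theorem~\ref{T2} to the function $cHr(H)^\sigma$, with $c>0$ small. On almost
every segment of the box in the direction of $x_i$, almost every point lies
in infinitely many intervals of radius $r(|\va|)^\sigma$ centred at points
where $\va\cdot\ff\in\ZZ$. By the Mass Transference Principle \cite{BV06}, the
limsup of the concentric intervals of radius $r(|\va|)$ has infinite
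$\sigma$-dimensional measure. These intervals consist of solutions of
(\ref{ineq}), and the slicing inequality \cite[Theorem 7.7]{Mat} gives the
claim.

\smallskip
{\textsf{Curves}}. When $d=1$ the level sets of a form are points, and the
averaging in Lemmas~\ref{L4} and \ref{L5} is unavailable. We can prove two
weaker statements.

First, let $\mathbf g$ be a non-degenerate $C^\infty$ curve and let
$\mathbf v\ne0$. Theorem~\ref{T2} applies to
$(s,t)\mapsto\mathbf g(s)+t\mathbf v$. So for each $\Psi$ with (\ref{sum})
divergent, $W(\mathbf g+t\mathbf v,\Psi)$ has full measure for almost every
$t$.

Secondly, the method of regular systems, as used in \cite{B99,BBKM}, gives
the following for every curve.

\begin{theorem}\label{T4}
Suppose that $\sum_Q\max_{Q/2<H\le Q}H^{n-1}\Psi(H)$ diverges. Then
$W(\ff,\Psi)$ has full measure for every non-degenerate curve $\ff$, and so
has $W_n(\Psi)$.
\end{theorem}

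\begin{proof}
Work near a point of non-degeneracy at which $f_1'\ne0$, and let $B$ be a
small interval there. Let $H=H_Q$ attain the maximum in the block $(Q/2,Q]$,
with $Q$ large. Put $T=c\varepsilon H/n$, where $c>0$ is small and fixed.

Apply Theorem A to $(f_2,\dots,f_n)$, with $K\asymp T$ and with
$\varepsilon>0$ sufficiently small in terms of $B$. For $x$ in a subset of $B$
of measure at least $|B|/2$, the convex body
$$
\Big|a_0+\sum_{i\ge2}a_if_i(x)\Big|<\varepsilon T^{1-n},\qquad
|a_i|<T\quad(2\le i\le n)
$$
contains no non-zero integer point. Its volume is $2^n\varepsilon$. By
Minkowski's second theorem, every translate of its $(n/\varepsilon)$-fold
dilation contains an integer point.

Hence there is an integral form $F$ with $a_1=H$, $|a_i|<cH$ for $i\ge2$, and
$|F(x)|\ll_BH^{1-n}$. Since $c$ is small, $|F'|\asymp H$. So $F$ has a root
within $\rho_Q=C_BH^{-n}$ of $x$, for some $C_B>0$.

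A maximal $\rho_Q$-separated set of such roots in $B$ therefore has
$\asymp|B|/\rho_Q$ elements. Let $E_Q$ be the union of the intervals of radius
$r_Q=\min(\rho_Q/2,c\Psi(H)/H)$ around them, and put $m_Q=r_Q/\rho_Q$. The
points of $E_Q$ satisfy (\ref{ineq}) with $|\va|=H$. We have
$|E_Q|\asymp m_Q|B|$ and $\sum m_Q=\infty$. For $Q<Q'$,
$$
|E_Q\cap E_{Q'}|\ll\frac{|B|}{\rho_Q}\Big(\frac{r_Q}{\rho_{Q'}}+1\Big)r_{Q'}
=|B|\Big(m_Qm_{Q'}+m_{Q'}\frac{\rho_{Q'}}{\rho_Q}\Big),
$$
and $\sum_{Q<Q'}\rho_{Q'}/\rho_Q\ll1$ for each $Q'$. These constants do not
depend on $B$. Now (\ref{BC}) and the density theorem give the first claim.

The vectors $\va$ used lie in a narrow cone around a coordinate half-axis.
So the reduction in the proof of Theorem~\ref{T3} gives the claim for
$W_n(\Psi)$.
\end{proof}

In particular, (\ref{sum}) gives the exact criterion for $W_n(\Psi)$, and on
all non-degenerate curves, whenever $\Psi$ is supported on a lacunary
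sequence. Whether it does so for every $\Psi$ remains open. We also do not
know whether Theorem~\ref{T2} holds under the smoothness assumption of
Theorem~\ref{T1}.

\end{document}
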